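\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\y}{\mathbf y}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}
\title{Nodal domains of Maass forms meeting a fixed segment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that every even Hecke--Maass cusp form for the modular group with large spectral parameter $t$ changes sign at least $t^{5/8-\ve}$ times on any fixed segment of the line of symmetry. The same lower bound follows for the number of nodal domains meeting the segment. Ghosh, Reznikov and Sarnak obtained the exponent $1/12$ under the Lindel\"of Hypothesis, and Zenz obtained $1/6$ unconditionally. The proof rests on two non-concentration theorems for the restriction of the form to the segment.
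\end{abstract}
\maketitle

\section{Introduction.}

The computations of Hejhal and Rackner \cite{HR92} indicate that a Maass cusp form of large eigenvalue cuts every fixed window of the modular surface into many nodal domains. This paper gives a lower bound for their number which holds for each individual even form.

Let $\Gamma=\operatorname{PSL}_2(\mathbb Z)$, $\X=\Gamma\backslash\mathbb H$ and $\sigma(z)=-\bar z$. Throughout, $\phi$ is a real-valued cusp form on $\X$ such that
\begin{itemize}
\item[(i)] $\Delta\phi+(\frac14+t_\phi^2)\phi=0$, with $t_\phi>0$;
\item[(ii)] $\phi\circ\sigma=\phi$;
\item[(iii)] $\phi$ is an eigenfunction of every Hecke operator $\mathsf T_n$;
\item[(iv)] $\|\phi\|_{L^2(\X)}=1$.
\end{itemize}
Bogomolny and Schmit \cite{BS02} predict that the total number of nodal domains of $\phi$ has order $t_\phi^2$. Ghosh, Reznikov and Sarnak \cite{GRS13} singled out the \emph{inert} domains, those preserved by $\sigma$. These are the domains which meet the fixed set $\delta\subset\X$ of $\sigma$, the image of the lines $\Re z=0$ and $\Re z=\frac12$. For a compact segment $\beta\subset\delta$, let ${\rm N}^\beta_{\rm in}(\phi)$ be the number of nodal domains meeting $\beta$, and ${\rm K}^\beta(\phi)$ the number of sign changes of $\phi$ on $\beta$. Then
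\begin{equation}\label{top}
1+\tfrac12{\rm K}^\beta(\phi)\le{\rm N}^\beta_{\rm in}(\phi)\ll_\beta t_\phi
\end{equation}
(see \cite[\S\S1, 2.1]{GRS13}; the upper bound uses \cite{TZ09}). The upper bound is expected to be the true order.

The main theorem of \cite{GRS13} states that ${\rm N}^\beta_{\rm in}(\phi)\gg t_\phi^{1/12-\ve}$, provided that $\beta$ is long enough and the Lindel\"of Hypothesis holds for $L(s,\phi)$. Jung \cite{Ju16} obtained the exponent $\frac18$ for almost all forms. Jang and Jung \cite{JJ18} showed that Quantum Unique Ergodicity (QUE) forces the number of sign changes to tend to infinity, without a rate. Ki \cite{Ki26} reached $t_\phi^{1-\ve}$ by assuming both Lindel\"of and an optimal $L^4$-bound on $\beta$, and these assumptions were weakened in \cite{KKL24}. The best unconditional bound for every form is due to Zenz \cite{Ze26}. It is $t_\phi^{1/6-\ve}$, for segments of the imaginary axis above $i$. Both $\frac1{12}$ and $\frac16$ come from the Iwaniec--Sarnak bound $\phi\ll t_\phi^{5/12+\ve}$ \cite{IS95}.

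We use no sup-norm bound of this kind. Instead we show directly that the mass of $\phi$ on $\beta$ cannot sit on a sparse set. Let $z(s)=x_0+ie^s$ with $x_0\in\{0,\frac12\}$. Let $I$ be a bounded open interval such that $z(\bar I)$ is disjoint from $\gamma z(\bar I)$ for all $\gamma\ne1$ in $\Gamma$. Every segment of $\delta$ contains the image of such an interval. Fix a nonzero $\chi\in C_c^\infty(I)$ and an even $\kappa\in C_c^\infty(-1,1)$, both with values in $[0,1]$, and put
\[
f(s)=\phi(z(s)),\qquad F=\kappa(D/t_\phi)(\chi f),\qquad D=-i\,d/ds .
\]
Thus $F$ is the restriction of $\phi$ with the waves nearly tangent to $\delta$ removed.

\begin{thm}\label{T1}
Let $r<\frac12$. Then $\int_E|F|^2\to0$ as $t_\phi\to\infty$, uniformly over all unions $E$ of at most $t_\phi^{\,r}$ intervals of length $t_\phi^{-1/2}$.
\end{thm}

\begin{thm}\label{T2}
Let $r<\frac58$. Then $\int_E|F|^2\to0$ as $t_\phi\to\infty$, uniformly over all unions $E$ of at most $t_\phi^{\,r}$ intervals of length $t_\phi^{-1}$.
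\end{thm}

\begin{rem}
The exponent $\frac12$ in Theorem \ref{T1} cannot be increased, since $O(t_\phi^{1/2})$ such intervals cover $I$. The Iwaniec--Sarnak bound gives Theorem \ref{T2} for $r<\frac16$.
\end{rem}

By QUE, a fixed share of the mass of $F$ lies close to the sign changes of $f$ (see Section 2). Hence Theorem \ref{T2} produces sign changes.

\begin{thm}\label{T3}
Let $\beta\subset\delta$ be a compact segment of positive length and let $\ve>0$. Then ${\rm K}^\beta(\phi)\ge t_\phi^{5/8-\ve}$ once $t_\phi$ is large in terms of $\beta$ and $\ve$.
\end{thm}

Combined with \eqref{top}, this gives the main result.

\begin{thm}\label{T4}
For every compact segment $\beta\subset\delta$ of positive length, every $\ve>0$ and every even Hecke--Maass cusp form $\phi$,
\[
{\rm N}^\beta_{\rm in}(\phi)\gg_{\beta,\ve}t_\phi^{\frac58-\ve}.
\]
\end{thm}

\begin{rem}
We do not reach the expected order $t_\phi$. The number $\frac58$ comes from Proposition \ref{weighted}. Even a version of that proposition with no loss would bring our argument only to $\frac23$.
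\end{rem}

Theorem \ref{T1} is proved in Section 4, after preparations in Section 3. We apply Hecke operators to the absolute value of a microlocal lift of $\phi$, through the inequality $|\mathsf T_pv|\le\mathsf T_p|v|$ which also underlies \cite{RS94} and \cite{BL03}, and then expand this absolute value spectrally. If it were concentrated, it would correlate with automorphic forms whose Hecke eigenvalues are biased. The large sieve shows that these are few, and none of them can concentrate. A second argument is needed when the Hecke eigenvalues of $\phi$ at the relevant primes are small.

Theorem \ref{T2} is proved in Section 5 by induction on scales, starting from Theorem \ref{T1}. The pre-trace formula relates $F$ to its own propagation from other lifts of the segment. Refined decoupling shows that this propagation spreads out a sparse function at a scale slightly finer than the one at which it is already known to be spread out.

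From now on $T=t_\phi$ is large. A quantity is \emph{negligible} if it is $O(T^{-A})$ for every $A$. The number $\ve>0$ is arbitrarily small and may change from line to line. Implied constants may depend on all fixed cutoffs and exponents, and $\|\cdot\|$ denotes an $L^2$-norm.

\section{Sign changes and concentration.}

Here we deduce Theorem \ref{T3} from Theorem \ref{T2}. The idea of detecting sign changes through the inequalities $J_0(\pi)<0$ and $\cos\pi<0$ is due to Jang and Jung \cite{JJ18}. We add a cutoff which removes the sign changes; compare \cite{Ze26}.

\subsection{The frequencies of $f$.}
By \cite[Theorem 6.1]{GRS13},
\begin{equation}\label{L2}
\|f\|_{L^2(\R)}\ll T^\ve .
\end{equation}
The transform $\hat f(\xi)=\int f(s)e^{-i\xi s}ds$ is the completed $L$-function of $\phi$ at $\frac12-i\xi$, times a factor which is $O(Te^{\pi T/2})$. Stirling's formula and the convexity bound give $\hat f(\xi)\ll(T+|\xi|)^{O(1)}e^{-\frac\pi2\max(0,|\xi|-T)}$. Hence, if $0<\eta\le1$ and $\omega$ is supported in $I$ with $\omega^{(j)}\ll_jT^{(1-\eta)j}$, then
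\begin{equation}\label{band}
\widehat{\omega f}(\xi)\ll_A|\xi|^{-A}\qquad\text{for }|\xi|\ge T+T^{1-\eta/2}.
\end{equation}
Schur's test gives, for any Lipschitz function $\omega$,
\begin{equation}\label{comm}
\|[\kappa(D/T),\omega]\|_{L^2\to L^2}\ll T^{-1}\sup|\omega'| .
\end{equation}

\begin{lem}\label{que}
Let $d\mu_T=\frac T{2\pi}|\widehat{\chi f}(T\xi)|^2d\xi$. There is $c_\chi>0$ such that, for all $\varphi\in C_c(-1,1)$,
\[
\int\varphi\,d\mu_T\to c_\chi\int_{-1}^1\frac{\varphi(\xi)\,d\xi}{\sqrt{1-\xi^2}} .
\]
In particular $\|F\|\ll1$.
\end{lem}

\begin{proof}
For even eigenfunctions satisfying microlocal QUE, \cite[Theorem 3.1]{JJ18} (following \cite{CTZ13}) gives this limit for the polynomials $\varphi=1-\xi^{2m}$. It is stated there for closed surfaces, but the proof is local: it uses Green's formula in a collar of the segment, and QUE for symbols supported over that collar. For our forms QUE is the theorem of Lindenstrauss and Soundararajan \cite{Li06,So10}.

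Taking differences, we get the limit for $\varphi=\xi^{2m}(1-\xi^2)$. By \eqref{L2} and \eqref{band} with $\eta=1$, the range $|\xi|>1$ contributes $O(T^{\ve-1/2})$ to this integral. So the even positive measures $(1-\xi^2)\,d\mu_T$ on $[-1,1]$ converge in moments, hence weakly, to $c_\chi\sqrt{1-\xi^2}\,d\xi$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}.}
Choose $I$ so that $z(I)$ projects into $\beta$. We have $\int_{-1}^1\cos(\pi\xi)(1-\xi^2)^{-1/2}d\xi=\pi J_0(\pi)<0$. So we can choose $\kappa$ equal to $1$ on $[-\frac12,\frac12]$ such that, by Lemma \ref{que},
\begin{equation}\label{neg}
\lim_{T\to\infty}\langle\cos(\pi D/T)F,F\rangle<0 .
\end{equation}

Suppose that ${\rm K}^\beta(\phi)\le T^{5/8-2\eta}$ along a sequence of forms, for some small $\eta>0$. Let $E$ be the set of points within $T^{\eta-1}$ of a sign change of $f$ in $I$. By Theorem \ref{T2}, $\int_E|F|^2\to0$. Take a smooth $\omega$ with values in $[0,1]$, equal to $1$ off $E$ and to $0$ within $\frac13T^{\eta-1}$ of the sign changes, with $\omega^{(j)}\ll_jT^{(1-\eta)j}$. Put $g=\omega\chi f$.

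Then $g(s)g(s+\pi/T)\ge0$ for all $s$, so $\langle\cos(\pi D/T)g,g\rangle\ge0$. Since $\cos\pi\xi\le\kappa(\xi)^2\cos\pi\xi$ for $|\xi|\le\frac32$, it follows from \eqref{band} that $g_1=\kappa(D/T)g$ satisfies
\[
\langle\cos(\pi D/T)g_1,g_1\rangle\ge-o(1).
\]
By \eqref{L2} and \eqref{comm}, $g_1=\omega F+o(1)=F+o(1)$ in $L^2$. This contradicts \eqref{neg}. \qed

\section{Preliminaries on the automorphic spectrum.}

\subsection{Blocks and norms.}
Let $G=\operatorname{PSL}_2(\R)$ and $\Y=\Gamma\backslash G$, with the Haar measure that projects to hyperbolic area. Put
\[
H=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
S=\tfrac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
W=\tfrac12\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\]
acting by right differentiation, and let $a_t=e^{tH}$ and $k_\theta=e^{\theta W}$. For $z=gi$ put $\hgt(g)=\hgt(z)=\max(1,\max_{\gamma\in\Gamma}\Im\gamma z)$. A disc of radius $d\ge1$ about $z$ covers each point of $\X$ at most $O(\hgt(z)e^d)$ times.

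The space $L^2(\Y)$ is the orthogonal sum of the constants, of irreducible cuspidal representations (chosen to consist of Hecke eigenfunctions), and of a direct integral of Eisenstein series over $t\ge0$. A \emph{block} is either one of these cuspidal representations or the part of the direct integral with $n\le t<n+1$, for an integer $n\ge0$.

Let $-\lambda$ be the eigenvalue of the Casimir operator $H^2+S^2-W^2$. Each nontrivial representation that occurs has an orthonormal basis $e_m$ with $e_m(gk_\theta)=e^{im\theta}e_m(g)$ and
\begin{equation}\label{ladder}
(H+iS)e_m=i\alpha_me_{m+1},\quad(H-iS)e_{m+1}=i\alpha_me_m,\quad\alpha_m=\sqrt{\lambda+m(m+1)} .
\end{equation}
In the principal series $\lambda=\frac14+t^2$ with $t$ real, and $m\in\mathbb Z$. For a holomorphic form of weight $2l\ge12$ we have $\lambda=l(1-l)$ and $m\ge l$. The remaining representations are the complex conjugates of the latter.

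For $0\le\tau\le2T$ define
\[
\|v\|_{(\tau)}^2=\|v\|^2+\|(H-i\tau)v\|^2+T^{-1}\big(\|Sv\|^2+\|Wv\|^2\big).
\]
The spectral decomposition is orthogonal for these norms too. In each representation $\lambda\|v\|^2=\|Hv\|^2+\|Sv\|^2-\|Wv\|^2$, and therefore $|\lambda-\tau^2|\,\|v\|^2\ll T\|v\|_{(\tau)}^2$. So for any $v$, its spectral component $v'$ in the range $|\lambda-\tau^2|\ge LT$ satisfies
\begin{equation}\label{loc}
\|v'\|^2\ll L^{-1}\|v\|_{(\tau)}^2 .
\end{equation}

Put $v^{[j]}=|v|(v/|v|)^j$, with value $0$ where $v=0$. The maps $\zeta\mapsto|\zeta|$ and $\zeta\mapsto\zeta^2/|\zeta|$ have Lipschitz constants $1$ and $2$. Applying this to difference quotients, in particular to those of $e^{-i\tau t}v(ga_t)$, gives
\begin{equation}\label{lip}
\|v^{[0]}\|_{(0)}\le\|v\|_{(\tau)},\qquad\|v^{[2]}\|_{(2T)}\le2\|v\|_{(T)} .
\end{equation}

\subsection{A restriction bound for one block.}

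\begin{lem}\label{circle}
If $v$ is a smooth vector in a block on which $|\lambda|\le2T^2$, then
\[
\int_0^{2\pi}|v(gk_\theta)|^2d\theta\ll T^\ve\hgt(g)^2\|v\|_{(0)}^2 .
\]
\end{lem}

\begin{proof}
By conjugation we may leave out the antiholomorphic representations. We claim that for $v=\sum v_me_m$ in a single representation, and for $M\ge1$,
\begin{equation}\label{two}
\alpha_m|v_m|^2\ll\|v\|^2+\|Hv\|^2,\qquad
\sum_{\alpha_m\le M}|e_m(g)|^2\ll(MT)^\ve M\hgt(g)^2 .
\end{equation}
The integral in the lemma is $2\pi\sum|v_m|^2|e_m(g)|^2$. We sum dyadically in $\alpha_m$ using \eqref{two}, except that for $\alpha_m>T^2$ we use $|m|\asymp\alpha_m$ and $|v_m|^2\le Tm^{-2}\|v\|_{(0)}^2$. This proves the lemma for a cuspidal block. For an Eisenstein block we first apply Cauchy--Schwarz in $t$. It remains to prove \eqref{two}.

\smallskip\noindent(i) \emph{The coefficients.}
By \eqref{ladder}, $(Hv)_{m+1}=\frac i2(\alpha_mv_m+\alpha_{m+1}v_{m+2})$. So $x_m=\alpha_m^{1/2}|v_m|$ satisfies
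\[
x_m\le q_mx_{m+2}+2\alpha_m^{-1/2}|(Hv)_{m+1}|,\qquad q_m=\alpha_{m+1}(\alpha_m\alpha_{m+2})^{-1/2}.
\]
Write $\alpha_m^2=(m-\mu_1)(m-\mu_2)$. For all $m$ that occur we have $|m-\mu_i|\ge\frac12$. Hence $\log q_m\ll\sum_i|m+1-\mu_i|^{-2}$, and all products of the $q_m$ are uniformly bounded. Choose $J$ with $1\le\sum_{0\le j\le J}\alpha_{m+2j}^{-1}\le3$. Then $x_{m+2j}\le\|v\|$ for some $j\le J$. Iterating up to this $j$ and using Cauchy--Schwarz gives $x_m\ll\|v\|+\|Hv\|$.

\smallskip\noindent(ii) \emph{The principal series.}
We use the averaging idea of \cite{BR02}. Let $w_m=(1+\alpha_m/M)^{-10}$ and $\mathcal N(z)=\sum w_m|e_m(g)|^2$. By Sobolev's inequality the series may be differentiated termwise, and \eqref{ladder} gives
\[
(H+iS)\mathcal N=i\sum_m\alpha_m(w_m-w_{m+1})e_{m+1}\bar e_m .
\]
Since $|\alpha_{m+1}-\alpha_m|\le1$, we get $|\nabla\mathcal N|\ll\mathcal N$. So $\mathcal N(z)$ is bounded by a constant times the integral of $\mathcal N$ over the unit disc about $z$. The integral of $|e_m|^2$ over this disc is $O(\hgt(z))$ for a cusp form. For an Eisenstein series it is $O(\hgt(z)(\hgt(z)+T+|m|)^\ve)$. This follows from the Maass--Selberg relation in weight $2m$, because the scattering coefficient has logarithmic derivative $O(\log(2+|t|+|m|))$ on the critical line. Summing against $w_m$ gives the claim.

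\smallskip\noindent(iii) \emph{The discrete series.}
Put $u=\sinh^2(d/2)$. By the Taylor expansion of the holomorphic form about $z$, the mean of $|e_l|^2$ on the circle of radius $d$ about $z$ is
\[
\sum_{j\ge0}p_j(u)|e_{l+j}(g)|^2,\qquad p_j(u)=\binom{2l+j-1}{j}\frac{u^j}{(1+u)^{2l+j}} .
\]
The area element is $4\pi\,du$, and $(2l-1)p_j$ is a probability density on $u>0$ with mean $(j+1)/(2l-2)$. Markov's inequality gives
\[
\sum_{j<L}|e_{l+j}(g)|^2\ll l\int_{u\le U}|e_l|^2,\qquad U=\frac L{l-1}.
\]
If $U\ge1$, the integral is $O(\hgt(z)U)$. For $U<1$ we use Deligne's bound and the bound of \cite{HL94} for the first Fourier coefficient. For $y\gg1$ they give
\[
\int_0^1|e_l(x+iy)|^2dx\ll l^\ve y\sum_{n\ge1}n^\ve\frac{(4\pi ny)^{2l-1}e^{-4\pi ny}}{(2l-1)!}\ll l^{\ve}y .
\]
Taking $z$ in the standard fundamental domain, we see that the integral is then $O(l^\ve\hgt(z)U^{1/2})$. As $l(U+U^{1/2})\asymp\alpha_{l+L-1}$, the claim follows.
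\end{proof}

\subsection{Mean values of Hecke eigenvalues.}
Fix $0<\varpi\le\frac1{10}$ and let $P=T^\varpi$. Sums over $p$ run over the primes in $(P,2P]$, whose number we call $Q$. On $L^2(\Y)$ we have $\mathsf T_nv(g)=n^{-1/2}\sum_\gamma v(\gamma g)$, where $\gamma$ runs over the integer matrices of determinant $n$ modulo $\operatorname{SL}_2(\mathbb Z)$. Put
\[
\cA_1=Q^{-1}\sum_p\mathsf T_p,\qquad\cA_2=Q^{-1}\sum_p\mathsf T_{p^2}=Q^{-1}\sum_p(\mathsf T_p^2-1).
\]
These operators are self-adjoint, preserve positivity, commute with $G$ and have norm $O(P)$. We write $\lambda_\pi(n)$, $A_1$ and $A_2$ for the eigenvalues of $\mathsf T_n$, $\cA_1$ and $\cA_2$ on a representation $\pi$.

If $\pi$ is nontrivial and $|\lambda|\le T^3$, then
\begin{equation}\label{fourth}
\sum_p\lambda_\pi(p)^4\ll PT^\ve,\qquad\text{and so}\qquad A_1,A_2\ll T^\ve .
\end{equation}
For Maass forms this is \cite[Lemma 3.6]{GRS13}, and in the other cases $|\lambda_\pi(p)|\le2$. By H\"older's inequality,
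\begin{equation}\label{holder}
A_2\ge-\tfrac9{10}\quad\Longrightarrow\quad Q^{-1}\sum_p|\lambda_\pi(p)|\gg T^{-\ve}.
\end{equation}

Let $\iota=0$ for cusp forms and $\iota=1$ for Eisenstein series. Call a block \emph{$c$-exceptional} if it contains a representation with $|\lambda|\le T^3$ and $\max(|A_1|,|A_2-\iota|)>T^{-c}$.

\begin{lem}\label{few}
There is an absolute constant $C_0$ such that, for fixed $0<c\le\varpi/10$, the number of $c$-exceptional blocks is $O(T^{C_0c/\varpi})$.
\end{lem}

\begin{proof}
This is Linnik's method of high moments, as in \cite{DK00}. The large sieve of Thorner and Zaman \cite{TZ21} implies that, for $n=2,3$ and an absolute $C$,
\[
\sum_\Pi\Big|\sum_{m\le N}b_m\lambda_\Pi(m)\Big|^2\ll(NX)^\ve(N+X^C)\sum_{m\le N}|b_m|^2 .
\]
Here $\Pi$ runs over the cuspidal representations of $\operatorname{PGL}_n$ over $\mathbb Q$ of level one and analytic conductor at most $X$. If $\pi$ is cuspidal, then $\lambda_\pi(p^j)=\lambda_\Pi(p)$ with $\Pi=\operatorname{sym}^j\pi$, for $j=1,2$. In level one, $\operatorname{sym}^2\pi$ is cuspidal \cite{GJ78} and determines the Hecke eigenvalues of $\pi$ (Ramakrishnan's appendix to \cite{DK00}). So each $\Pi$ arises from at most two blocks, and we may take $X=T^4$. Choose an integer $k\ll1/\varpi$ with $P^k\ge X^C+T^2$.

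Let $s_i=\sum_p\lambda_\Pi(p)^i$ and suppose that $|s_1|>QT^{-c}$. By \eqref{fourth}, $|s_i|\le s_2^{i/2}=o(|s_1|^i)$ for $i\ge2$. Newton's identities then show that
\[
\sum_{p_1<\dots<p_k}\lambda_\Pi(p_1\cdots p_k)=(1+o(1))\frac{s_1^k}{k!}.
\]
By the large sieve, the number of such $\Pi$ is $\ll T^\ve P^kQ^k(QT^{-c})^{-2k}\ll T^{2kc+\ve}$.

For Eisenstein series, $A_1$ and $A_2-1$ are $2Q^{-1}\Re\sum_pp^{ijt}$ with $j=1$ and $j=2$. The discrete mean value theorem \cite[Theorem 9.4]{IK04}, applied to the $k$-th power of the sum, gives the same count.
\end{proof}

\section{Restriction at the scale $T^{-1/2}$.}

\subsection{Hecke operators on thin sets.}
Let $0<\vartheta\le1$. A Borel set $B\subset\Y$ is \emph{$\vartheta$-thin} if there is a positive measure $\varsigma$ on $G$ with $\int\hgt^2d\varsigma\le T^{-\vartheta}$ such that
\[
\int_Bu\le\int_G\int_{-1}^1\int_0^{2\pi}u(gk_\theta a_t)\,d\theta\,dt\,d\varsigma(g)
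\]
for all continuous $u\ge0$ on $\Y$. The model is the set of geodesic arcs passing through a small set of points.

A $\vartheta$-thin set has volume $O(T^{-\vartheta})$. Translation by $a_t$ with $|t|\le1$ is bounded for $\|\cdot\|_{(0)}$. So Lemma \ref{circle} and approximation by smooth vectors give
\begin{equation}\label{block}
\|1_Bv\|\ll T^{\ve-\vartheta/2}\|v\|_{(0)}
\end{equation}
for $v$ in a block on which $|\lambda|\le2T^2$.

If $\vartheta>8\varpi$, then the set
\begin{equation}\label{grow}
B\cup\{\cA_21_B>0\}\quad\text{is $(\vartheta-8\varpi)$-thin.}
\end{equation}
Indeed, its indicator function is at most $1_B+\sum_pp\mathsf T_{p^2}1_B$. By self-adjointness it suffices to add to $\varsigma$ its left translates by $O(P^3)$ matrices of determinant $p^2$. Each of these multiplies $\hgt^2$ by at most $p^4$.

In the next three statements, $B$ is $\vartheta$-thin and $\varpi\le\vartheta/10$. The exponents $c,c'>0$ depend only on $\vartheta$ and $\varpi$.

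\begin{lem}\label{zero}
For every $\Psi$ with $\|\Psi\|_{(0)}<\infty$,
\[
\|1_B\cA_1\Psi\|\ll T^{-c}\|\Psi\|_{(0)},\qquad\|1_B\cA_2\Psi\|\le\|\Psi\|+O(T^{-c}\|\Psi\|_{(0)}).
\]
\end{lem}

\begin{proof}
Let $\|\Psi\|_{(0)}=1$. By Lemma \ref{few} we can choose $c\le\varpi/10$ so that there are $O(T^{\vartheta/4})$ blocks which are $c$-exceptional. The constant component of $\Psi$ contributes $O(PT^{-\vartheta/2})$. The blocks on which $|\lambda|>T^2$ throughout contribute $O(PT^{-1/2})$, by \eqref{loc}. The remaining exceptional blocks contribute $O(PT^{\ve-\vartheta/2+\vartheta/8})$, by \eqref{block} and Cauchy--Schwarz. All of these are $O(T^{-c})$. On the rest of the spectrum $|A_1|\le T^{-c}$ and $|A_2|\le1+T^{-c}$.
\end{proof}

The first bound will handle $\phi$ unless the $\lambda_\phi(p)$ are mostly small. In that case $A_2$ is close to $-1$, and the second bound is just too weak, because of the Eisenstein series. We recover a saving from the next lemma.

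\begin{lem}\label{double}
If $v$ is supported in $B$, then $\langle\cA_2v,v\rangle\le O(T^{-c'}\|v\|_{(2T)}^2)$.
\end{lem}

\begin{proof}
Let $\|v\|_{(2T)}=1$ and let $c'<c$ be small. By \eqref{loc}, the constants and the range $|\lambda|>T^3$ contribute $O(P/T)$. By \eqref{loc} and \eqref{fourth}, the rest of the range $|\lambda-4T^2|\ge T^{1+2c'}$ contributes $O(T^{-c'})$. The part of the remaining spectrum where $A_2\le T^{-c'}$ contributes at most $T^{-c'}$.

By Lemma \ref{few}, what is left of $v$ is an orthogonal sum of $T^{O(c'/\varpi)}$ spectral components $v'$ on which $A_2>0$. Each is either in one cuspidal representation, or in the Eisenstein spectrum with $t$ confined to an interval of length $1/(8\log2P)$.

For each $v'$ there are $x_p\in[-1,1]$ such that $\mathcal B=Q^{-1}\sum x_p\mathsf T_p$ acts on the spectrum of $v'$ by a multiplier $\gg T^{-\ve}$. In the cuspidal case take $x_p=\operatorname{sgn}\lambda_\pi(p)$ and use \eqref{holder}. In the Eisenstein case take $x_p=\cos(t_0\log p)$, with $t_0$ a point of the interval at which $A_2>0$. The multiplier exceeds $\frac12$ at $t_0$, hence $\frac14$ on the interval.

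Thus $v'=\mathcal Bv''$ with $\|v''\|_{(2T)}\ll T^\ve$, and $|v'|\le\cA_1|v''|$ pointwise. Lemma \ref{zero} and \eqref{lip} give
\[
\|v'\|^2=\langle v,v'\rangle\le\|1_Bv'\|\ll T^{\ve-c}.
\]
By \eqref{fourth}, these components together contribute $O(T^{-c'})$ if $c'$ is small enough.
\end{proof}

\begin{prop}\label{contract}
Suppose that $v$ and $\cA_2v$ are both supported in $B$, and that $\|v\|_{(T)}$ and $\|\cA_2v\|_{(T)}$ are $O(T^\ve)$ for every $\ve>0$. Then $\|\cA_2v\|\le\frac34\|v\|+o(1)$.
\end{prop}

\begin{proof}
Let $u$ be supported in $B$, with $\|u\|_{(T)}\ll T^\ve$. The real numbers $c_j=\langle\cA_2u^{[j]},u^{[j]}\rangle$ are the integrals of $\cos j\varphi$ against one positive measure, where $\varphi=\arg u(\gamma g)-\arg u(g)$. De la Vall\'ee Poussin's inequality $3\pm4\cos\varphi+\cos2\varphi\ge0$ gives $4|c_1|\le3c_0+c_2$. By \eqref{lip} and Lemmas \ref{zero} and \ref{double}, $c_0\le\|u\|^2+o(1)$ and $c_2\le o(1)$. Hence
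\[
|\langle\cA_2u,u\rangle|\le\tfrac34\|u\|^2+o(1).
\]
Apply this to $u=v\pm\frac43\cA_2v$ and subtract. We get
$\frac{16}3\|\cA_2v\|^2\le\frac32\|v\|^2+\frac83\|\cA_2v\|^2+o(1)$, which is the assertion.
\end{proof}

\subsection{The microlocal lift.}
Let $e_m$ be the basis of the representation generated by $\phi=e_0$. Fix $\psi\in C_c^\infty(\R)$ with $\psi(0)=1$. We use a smoothed form of Wolpert's lift \cite{Wo01},
\[
\tilde\phi=T^{-1/4}\sum_m\psi(m/\sqrt T)e_m .
\]
The difference $\alpha_m-T$ is a function of $m/\sqrt T$ which is bounded in $C^\infty$ on compact sets. By \eqref{ladder}, each of the operators $H-iT$, $T^{-1/2}S$ and $T^{-1/2}W$ therefore maps such a sum to another one, with $\psi$ staying in a bounded subset of $C_c^\infty$. (The first produces a second difference of $\psi$, and the second a first difference.) Hence
\begin{equation}\label{words}
\|Z\tilde\phi\|\ll_Z1
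\end{equation}
for every word $Z$ in these three operators.

Let $E$ be as in Theorem \ref{T1}, with $0\le r<\frac12$. Since $F$ is negligible in $L^2(\R\setminus I)$, we may assume that $E\subset I$. Write $z(s)=g_0a_si$. The map $(s,\theta,t)\mapsto g_0a_sk_\theta a_t$ gives coordinates on an open subset of $G$ for $\sin\theta\ne0$. In them $H=\partial_t$, and Haar measure is a multiple of $|\sin\theta|\,ds\,d\theta\,dt$. Choose smooth cutoffs with values in $[0,1]$ as follows.
\begin{itemize}
\item $\omega_1(s)$ equals $1$ on $E$, is supported within $T^{-1/2}$ of $E$, and has $\omega_1^{(j)}\ll_jT^{j/2}$.
\item $\omega_2(\theta)$ is supported in $\sin\theta\ne0$, and equals $1$ when $\cos\theta$ lies in a neighbourhood of the support of $\kappa$.
\item $\omega_3(t)$ is supported in $(-1,1)$, and $\omega_3(0)=1$.
\end{itemize}
Let $\omega$ be the function on $\Y$ obtained by summing $\omega_1\omega_2\omega_3$ over $\Gamma$. It is bounded, and its support $B$ is $\vartheta$-thin with $\vartheta=\frac12(\frac12-r)$. By the product rule, \eqref{words} also holds with $v=\omega\tilde\phi$ in place of $\tilde\phi$.

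\begin{prop}\label{lift}
As $T\to\infty$, $\int_\Y\omega|\tilde\phi|^2\to0$.
\end{prop}

\begin{proof}
Fix $n\ge1$ and take $\varpi=\vartheta/(20n)$. Let $A_2$ be the eigenvalue of $\cA_2$ on $\phi$. If $A_2\ge-\frac9{10}$, then \eqref{holder} gives $|\tilde\phi|\ll T^\ve\cA_1|\tilde\phi|$. By Lemma \ref{zero} and \eqref{lip}, $\|1_B\tilde\phi\|\ll T^{\ve-c}$.

Now suppose that $A_2<-\frac9{10}$. By \eqref{grow}, the functions $\cA_2^jv$ with $j\le n$ are all supported in one $\frac\vartheta2$-thin set. For each word $Z$, \eqref{loc} shows that the component of $Zv$ with $|\lambda-T^2|\ge T^2/2$ has norm $O(T^{-1/2})$. With \eqref{fourth} this gives
\[
\|\cA_2^jv\|_{(T)}\ll T^\ve+P^nT^{-1/2}\ll T^\ve .
\]
So Proposition \ref{contract} can be applied $n$ times, and
\[
(\tfrac9{10})^n\int\omega|\tilde\phi|^2\le|\langle\cA_2^nv,\tilde\phi\rangle|\le(\tfrac34)^n\|v\|\,\|\tilde\phi\|+o(1).
\]
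In either case $\limsup\int\omega|\tilde\phi|^2\ll(\frac56)^n$, with a constant independent of $n$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}.}
We return from $\Y$ to the geodesic by velocity averaging, as in \cite{GLPS88}. Put $\Theta(s,\theta)=\omega_1(s)\chi(s)\tilde\phi(g_0a_sk_\theta)$, so that
\[
\omega_1\chi f=\frac{T^{1/4}}{2\pi}\int_0^{2\pi}\Theta\,d\theta .
\]
For fixed $\theta$, the derivative $\partial_s$ acts on $\tilde\phi(g_0a_sk_\theta)$ as $H\cos\theta+S\sin\theta$. Let $\mathcal D=T^{-1/2}(\partial_s-iT\cos\theta)$. Then $\mathcal D^j\Theta$ is a finite sum of bounded functions times functions $(Z\tilde\phi)(g_0a_sk_\theta)$. By \eqref{words} and Sobolev's inequality, $\mathcal D^j\Theta\ll_jT^2$.

For smooth $u$ on $\Y$, differentiating $\omega_3(t)^2|u(ga_t)|^2$ gives
\[
|u(g)|^2\ll\int\omega_3(t)\,\big(|u|^2+|u|\,|(H-iT)u|\big)(ga_t)\,dt .
\]
Integrate this over $g=g_0a_sk_\theta$, and recall that $|\sin\theta|\gg1$ on the support of $\omega_2$. By \eqref{words} and Proposition \ref{lift}, we obtain in $L^2(ds\,d\theta)$
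\[
\|\omega_2\mathcal D\Theta\|\ll1,\qquad\|\omega_2\Theta\|=o(1).
\]

Take Fourier transforms in $s$, and let $\xi/T$ lie in the support of $\kappa$. The operator $\mathcal D$ becomes multiplication by $iT^{-1/2}(\xi-T\cos\theta)$. On the support of $1-\omega_2$ this has size $\gg T^{1/2}$, so $(1-\omega_2)\hat\Theta$ is negligible. For fixed $L\ge1$ we have
\[
\int_0^{2\pi}\frac{d\theta}{L^2+T^{-1}(\xi-T\cos\theta)^2}\ll\frac1{L\sqrt T}.
\]
Cauchy--Schwarz in $\theta$ and Plancherel's theorem now give
\[
\|\kappa(D/T)(\omega_1\chi f)\|^2\ll L\|\omega_2\Theta\|^2+L^{-1}\|\omega_2\mathcal D\Theta\|^2+o(1).
\]
As $L$ is arbitrary, the left side tends to $0$. By \eqref{L2} and \eqref{comm}, so does $\|\omega_1F\|$. All the estimates were uniform in $E$. \qed

\section{Restriction to sparse sets.}

We call an operator \emph{admissible} if it has the form
\[
Uw(x)=T^{1/2}\int e^{iT\Phi(x,y)}b(x,y)w(y)\,dy
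\]
with the following properties. The amplitude $b$ is supported in a fixed closed square and is bounded in $C^\infty$ uniformly in $T$. The phase $\Phi$ is a fixed real smooth function near that square, on which
\begin{equation}\label{curv}
\Phi_{xy}\ne0,\qquad\partial_x\partial_y\log|\Phi_{xy}|\ne0 .
\end{equation}
By H\"ormander's theorem \cite[Ch.~IX, \S1]{St93}, $U$ is bounded on $L^2$ uniformly in $T$. The second condition in \eqref{curv} rules out the phase $xy$. For that phase a Dirac comb with $T^{1/2}$ teeth is mapped to another one, and no exponent above $\frac12$ could be reached in this way.

\subsection{The pre-trace formula.}
We shorten the spectral window by using long geodesic arcs, in the manner of \cite{Be77}.

\begin{lem}\label{pretrace}
There is a constant $C$ such that for each $n\ge1$ there are finitely many admissible operators $U_i$ with
\[
|\langle F,w\rangle|^2\le\Big(\frac Cn+o(1)\Big)\|w\|^2+\sum_i|\langle U_iw,w\rangle|\qquad(w\in L^2(\R)).
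\]
\end{lem}

\begin{proof}
Let $1-\xi^2\ge c_1>0$ on the support of $\kappa$, and fix $L\ge4$ with $c_1\cosh(L-3)>1$. Let $0<c_2<1$ be smaller than the distance from $z(I)$ to its nontrivial $\Gamma$-translates. Take an even Schwartz function $h_0\ge0$ with $h_0(0)=1$ and with $\hat h_0$ supported in $[-c_2,c_2]$. Write
\[
h_1(t)=h_0(t)\Big|\frac1n\sum_{j=1}^ne^{ijLt}\Big|^2=\frac1nh_0(t)+h_2(t).
\]
Then $\hat h_2$ is supported in $L-1\le|u|\le nL$. Let $k_j(d)$ be the point-pair invariant with Selberg transform $h_j(t-T)+h_j(t+T)$.

Put $v=\chi\kappa(D/T)w$, so that $\langle F,w\rangle=\langle f,v\rangle$. Put $\Phi_\gamma(x,y)=\operatorname{dist}(z(x),\gamma z(y))$. In the pre-trace formula \cite{Iw02} the constant eigenfunction contributes negligibly, and all other terms are nonnegative. Up to a negligible multiple of $\|w\|^2$, we therefore have
\[
|\langle F,w\rangle|^2\le\sum_{\gamma\in\Gamma}\iint\big(\tfrac1nk_0+k_2\big)(\Phi_\gamma(x,y))\,v(y)\overline{v(x)}\,dx\,dy .
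\]

For $k_0$ only $\gamma=1$ occurs, and $\Phi_1=|x-y|$. The Fourier transform in $s$ of the spherical function $P_{-1/2+it}(\cosh s)$ is a constant times
\[
\frac{|\Gamma(\frac14+\frac i2(t+\xi))\Gamma(\frac14+\frac i2(t-\xi))|^2}{|\Gamma(\frac12+it)|^2}\ll(1+|t+\xi|)^{-1/2}(1+|t-\xi|)^{-1/2}.
\]
Integrate this against the Plancherel measure $t\tanh(\pi t)\,dt$. It follows that the Fourier transform of $k_0(|s|)$ is $O(T)$ everywhere, and $O(1)$ when $1-(\xi/T)^2\ge c_1/2$. Outside that range $\hat v$ is negligible. So this term is $O(\|w\|^2/n)$.

For $k_2$ we have
\[
k_2(d)=-\frac1{\pi^2\sqrt2}\int_d^\infty\frac{(\hat h_2(u)\cos Tu)'}{\sqrt{\cosh u-\cosh d}}\,du .
\]
This vanishes for $d>nL$ and is negligible for $d\le L-2$. Elsewhere only the endpoint $u=d$ matters. Thus, up to a negligible error, $k_2(d)=T^{1/2}\sum_\pm e^{\pm iTd}b_\pm(d)$, with $b_\pm$ supported in $[L-3,nL]$ and bounded in $C^\infty$. Only finitely many $\gamma$ contribute.

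Fix one of them and write $\Phi=\Phi_\gamma$. Move the factors $\chi$ and $\kappa(D/T)$ from $v$ onto the kernel. By stationary phase, the kernel keeps its form up to a negligible operator, and its amplitude becomes supported where
\[
\Phi\ge L-3,\qquad1-\Phi_x^2\ge c_1,\qquad1-\Phi_y^2\ge c_1 .
\]
It suffices to check \eqref{curv} on this set and then use a partition of unity. The second variation of hyperbolic distance gives
\[
|\Phi_{xy}|\sinh\Phi=\sqrt{1-\Phi_x^2}\,\sqrt{1-\Phi_y^2}\ge c_1 .
\]
By the sine rule, $\sqrt{1-\Phi_x^2}\,\sinh\Phi$ is the hyperbolic sine of the distance from $\gamma z(y)$ to the geodesic $z(\R)$. So it depends only on $y$. Likewise $\sqrt{1-\Phi_y^2}\,\sinh\Phi$ depends only on $x$. Hence
\[
\partial_x\partial_y\log|\Phi_{xy}|=-3\,\partial_x\partial_y\log\sinh\Phi=3\,\frac{\Phi_x\Phi_y-\Phi_{xy}\sinh\Phi\cosh\Phi}{\sinh^2\Phi}.
\]
This is nonzero because $|\Phi_x\Phi_y|\le1<c_1\cosh\Phi$.
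\end{proof}

\subsection{A weighted oscillatory integral estimate.}
Let $\psi(x;\y)$ be real and smooth near the product of a compact interval and a compact rectangle in $\R^2$. Assume the Carleson--Sj\"olin condition
\begin{equation}\label{CS}
\det(\nabla_\y\psi_x,\nabla_\y\psi_{xx})\ne0 .
\end{equation}
For $a$ supported in the interval and large $\Lambda$, put $\cE a(\y)=\int a(x)e^{i\Lambda\psi(x;\y)}dx$.

\begin{prop}\label{weighted}
Let $1\le N\le\Lambda^{1/2}$ and $V\ge1$. Let $\nu$ be a positive measure on the rectangle which gives each square of side $\ell\in[\Lambda^{-1},1]$ mass at most $\min(V\ell^2,\ell^2+\ell/N)$. Then
\[
\int|\cE a|\,d\nu\ll\Lambda^\ve\big(V^{1/6}\Lambda^{-1/2}+\Lambda^{-1/4}N^{-1/2}\big)\|a\| .
\]
\end{prop}

\begin{proof}
The division into heavy and light tubes, and the treatment of the light ones, follow Guth, Iosevich, Ou and Wang \cite{GIOW20}. We may assume that the interval and rectangle are small and that $\|a\|=1$. Here $\lesssim$ means $\ll\Lambda^{O(\ve)}$, and we omit errors which are $O(\Lambda^{-A})$ for all $A$.

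A partition of unity and local Fourier series give $a=\sum c_\TT a_\TT$ with $\sum|c_\TT|^2\ll1$. The sum is indexed by $(x_1,\xi)\in(\Lambda^{-1/2}\mathbb Z)^2$, and
\[
a_\TT(x)=\Lambda^{1/4}\zeta(\Lambda^{1/2}(x-x_1))e^{-i\Lambda\xi x}
\]
for a fixed bump function $\zeta$. Each $\cE a_\TT$ is $O(\Lambda^{-1/4})$ and decays rapidly away from the tube
\[
\TT=\{\y:|\psi_x(x_1;\y)-\xi|\le\Lambda^{\ve-1/2}\}.
\]
Only the $O(\Lambda)$ tubes with $\xi\ll1$ matter.

We use the refined decoupling theorem in the following form. \emph{Let $\mathcal W$ be a set of tubes, and suppose that each point of a set $\Omega$ lies in at most $M\ge1$ of them. If $\Omega'$ is the $\Lambda^{-1/2}$-neighbourhood of $\Omega$, then}
\begin{equation}\label{dec}
\int_{\Omega'}\Big|\sum_{\TT\in\mathcal W}c_\TT\cE a_\TT\Big|^6\lesssim M^2\sum_{\TT\in\mathcal W}\int|c_\TT\cE a_\TT|^6\lesssim M^2\Lambda^{-2}\sum_{\TT\in\mathcal W}|c_\TT|^6 .
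\end{equation}
For straight tubes this is \cite[Theorem 4.2]{GIOW20}. Under the Carleson--Sj\"olin condition it is due to Iosevich, Liu and Xi \cite[\S5]{ILX22}; see also \cite{GWX25} and \cite[\S3]{BHR26} for operators written as here.

Call $\TT$ \emph{heavy} if $\nu(\TT)>C\Lambda^{\ve-1/2}$, where $C$ is a large constant, and \emph{light} otherwise.

\smallskip\noindent(i) \emph{The light tubes.}
By dyadic decomposition it suffices to treat a set $\mathcal W$ of light tubes with $|c_\TT|\asymp q$, on the set $\Omega$ of points lying in between $M/2$ and $M$ of them. Let $u=\sum_{\mathcal W}c_\TT\cE a_\TT$. Since the tubes are light, $\nu(\Omega)\lesssim|\mathcal W|\Lambda^{-1/2}/M$. Also $\nu(\Omega)\ll1$.

After a fixed smooth cutoff, $u$ has frequencies $O(\Lambda)$. So $|u|^6$ is bounded by a rapidly decaying average of itself at scale $\Lambda^{-1}$, which gives $\int_\Omega|u|^6d\nu\ll V\int_{\Omega'}|u|^6$. By H\"older's inequality and \eqref{dec},
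\[
\int_\Omega|u|\,d\nu\lesssim\big(VM^2\Lambda^{-2}|\mathcal W|q^6\big)^{1/6}\nu(\Omega)^{1/3}
\lesssim V^{1/6}\Lambda^{-1/2}|\mathcal W|^{1/2}q\ll V^{1/6}\Lambda^{-1/2}.
\]

\smallskip\noindent(ii) \emph{The heavy tubes.}
Let $\nu_X=\nu*X^2\varphi(X\,\cdot)$, where $\varphi\ge0$ is a bump function of integral $1$ supported near $0$. Then $\nu_X\ll1+X/N$ for $1\le X\le\Lambda$. Hence the integral of $|\hat\nu|^2$ over the disc of radius $X$ is $\ll\|\nu_X\|^2\ll1+X/N$. Summing over dyadic $X$, we find that $g=\nu_{\sqrt\Lambda}-\nu_N$ satisfies
\[
\|g\|_{H^{-1/2}}^2\ll\sum_{1\le X\le\Lambda}\frac{1+X/N}{X}\min(1,X/N)^2\lesssim\frac1N .
\]

Let $\mathcal Rg(x,\cdot)$ be the density of the push-forward of $g\,d\y$ under $\psi_x(x;\cdot)$. By \eqref{CS}, this Radon transform has nonvanishing rotational curvature. Therefore $\|\mathcal Rg\|\ll\|g\|_{H^{-1/2}}$ \cite[Ch.~XI, \S3]{St93}. For $|x-x_1|\le\Lambda^{-1/2}$ we have
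\[
\nu(\TT)\le\int_{|\xi'-\xi|\le2\Lambda^{\ve-1/2}}\mathcal R\nu_{\sqrt\Lambda}(x,\xi')\,d\xi' .
\]
As $\mathcal R\nu_N\ll1$, for a heavy tube the integrand may be replaced by $2|\mathcal Rg|$. Apply Cauchy--Schwarz, average over $x$, and sum over the heavy tubes. This gives
\[
\sum_{\TT\ {\rm heavy}}\nu(\TT)^2\lesssim\|\mathcal Rg\|^2\lesssim N^{-1}.
\]
So the heavy tubes contribute $\ll\Lambda^{-1/4}\sum|c_\TT|\nu(\TT)\lesssim\Lambda^{-1/4}N^{-1/2}$.
\end{proof}

\subsection{Sparse functions spread out.}

\begin{prop}\label{spread}
Let $U$ be admissible, and let $T^{1/2}\le\Lambda\le T^{2/3}$, $1\le R\le T$ and $Y\ge1$. Suppose that $w$ is supported in a set $E$ and that, for every interval $J$ of length $\Lambda^{-1}$,
\[
\int_J|w|^2\le\frac Y\Lambda,\qquad|E\cap J|\le\frac{YR}{T\Lambda}.
\]
Let $a$ be real, with $\|a\|\ll1$ and with $\hat a$ supported in $\Lambda/4\le|\xi|\le4\Lambda$. Then
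\[
\int a|Uw|^2\ll T^\ve Y^2\Big(\Lambda^{1/2}(R/T)^{5/6}+RT^{-1/2}\Lambda^{-1/4}\Big).
\]
\end{prop}

\begin{proof}
The integral equals $T\iint w(y_1)\overline{w(y_2)}\mathcal K(y_1,y_2)\,dy_1dy_2$, where
\[
\mathcal K(y_1,y_2)=\int a(x)b(x,y_1)\overline{b(x,y_2)}e^{iT(\Phi(x,y_1)-\Phi(x,y_2))}dx .
\]
The phase has $x$-derivative of size $T|y_1-y_2|$, and its higher $x$-derivatives are $O(T|y_1-y_2|)$. In view of the support of $\hat a$, the kernel $\mathcal K$ is negligible unless $T|y_1-y_2|\asymp\Lambda$. So put $\rho=\Lambda/T$, $y_1=y+\rho h/2$ and $y_2=y-\rho h/2$, with $|h|\asymp1$.

Since $|\mathcal K|$ is symmetric, we may replace $|w(y_1)w(y_2)|$ by $|w(y_2)|^21_E(y_1)$. Up to a negligible error this gives
\[
\Big|\int a|Uw|^2\Big|\le\frac{Y^2\Lambda R}T\int|\mathcal K|\,d\nu,\qquad
d\nu=\frac T{Y^2R}|w(y_2)|^21_E(y_1)\,dy\,dh .
\]

Consider a square of side $\ell\ge\Lambda^{-1}$ in the $(y,h)$-plane. On it $y_2$ ranges over an interval of length $O(\ell)$, where $|w|^2$ has integral $O(Y\ell)$. For fixed $y_2$, the set of $h$ in the square with $y_2+\rho h\in E$ has measure at most $\ell$. Its measure is also
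\[
\ll\frac{YR}{\rho T}\big(\rho\ell+\Lambda^{-1}\big)=\frac{YR}T\Big(\ell+\frac T{\Lambda^2}\Big).
\]
So a constant multiple of $\nu$ satisfies the hypothesis of Proposition \ref{weighted}, with $V=T/R$ and $N=\Lambda^2/T\in[1,\Lambda^{1/2}]$.

Since $T\rho^3\le1$, Taylor's formula shows that the phase of $\mathcal K$ differs from $\Lambda h\Phi_y(x,y)$ by a function of $(x,y,h)$ which is bounded in $C^\infty$. Absorb this into the amplitude, and expand the amplitude in a Fourier series in $\y=(y,h)$. We get $|\mathcal K|\le\sum_j|\cE(ab_j)|$ with $\sum_j\sup|b_j|\ll1$, where $\cE$ has the phase $\psi=h\Phi_y(x,y)$. For this phase the determinant in \eqref{CS} is
\[
h(\Phi_{xyy}\Phi_{xxy}-\Phi_{xxyy}\Phi_{xy})=-h\,\Phi_{xy}^2\,\partial_x\partial_y\log|\Phi_{xy}|,
\]
which is nonzero by \eqref{curv}. Proposition \ref{weighted} now gives the stated bound.
\end{proof}

\subsection{Proof of Theorem \ref{T2}.}
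We may assume that $\frac12\le r<\frac58$. Put $R=T^r$ and $\eta=\frac1{10}(\frac58-r)$. Take a sequence of forms and, for each, a set $E_0\subset I$ covered by at most $R$ intervals of length $1/T$. We must show that $\int_{E_0}|F|^2\to0$.

Call $m$ \emph{good} if, for every $\vartheta>0$, we have $\int_E|F|^2\to0$ whenever the sets $E\subset E_0$ are covered by $O(T^{m-\vartheta})$ intervals of length $T^{-m}$. By Theorem \ref{T1}, $m=\frac12$ is good. We will show that if $m\in[\frac12,r]$ is good, then so is $m+\eta$. After finitely many steps some $m\in(r,1)$ is good, and taking $E=E_0$ proves the theorem.

So let $E\subset E_0$ be covered by $O(T^{m+\eta-\vartheta})$ disjoint intervals of length $T^{-m-\eta}$, which we call \emph{short}. Partition $\R$ into intervals $J$ of length $T^{-m}$. Discard $J$ if one of the following holds:
\begin{itemize}
\item $\int_J|F|^2>T^{\eta-m}$;
\item $|E_0\cap J|>T^{\eta-m}R/T$;
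\item $J$ meets more than $T^{\eta-\vartheta/2}$ short intervals.
\end{itemize}
Since $\|F\|\ll1$ and $|E_0|\le R/T$, we discard $O(T^{m-\eta}+T^{m-\vartheta/2})$ intervals. As $m$ is good, the part of $E$ inside them carries mass $o(1)$. Let $E'$ be the rest of $E$ and put $w=1_{E'}F$. It remains to prove that $\|w\|\to0$.

Take a Schwartz function $\varphi\ge0$ with $\varphi\ge1$ on $[-1,1]$ and with $\hat\varphi$ supported in $[-1,1]$. Put
\[
a(x)=\sum_j\varphi(T^{m+\eta}(x-x_j)),
\]
where $x_j$ runs over the centres of the short intervals that meet $E'$. Then $a\ge1_{E'}$ and $\|a\|\ll1$. A smooth dyadic partition of frequencies gives $a=a_0+\sum_\Lambda a_\Lambda$. Here $a_0$ has frequencies $O(T^m)$, and each $a_\Lambda$ is as in Proposition \ref{spread}, with $T^m\le\Lambda\le T^{m+\eta}$. Each interval of length $T^{-m}$ contains $O(T^{\eta-\vartheta/2})$ of the points $x_j$, so $\sup|a_0|\ll T^{-\vartheta/2}$.

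For each of these $\Lambda$, the function $w$ and the set $E'$ satisfy the hypotheses of Proposition \ref{spread} with $Y=2T^{2\eta}$. Moreover $T^{1/2}\le\Lambda\le T^{r+\eta}$. Hence, for every admissible $U$,
\[
\int_{E'}|Uw|^2\le\int a|Uw|^2\ll T^{-\vartheta/2}+T^{4\eta+\ve}\Big(T^{\frac43(r-\frac58)+\frac\eta2}+T^{r-\frac58}\Big)=o(1).
\]
As $w$ is supported in $E'$, this gives $\langle Uw,w\rangle\to0$. Lemma \ref{pretrace} now shows that
\[
\limsup\|w\|^4=\limsup|\langle F,w\rangle|^2\ll\frac1n
\]
for every $n$. Thus $\|w\|\to0$, and $m+\eta$ is good. This completes the proof of Theorem \ref{T2}, and with it the proofs of Theorems \ref{T3} and \ref{T4}. \qed

\end{document}
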